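\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{lemma}[theor]{Lemma}
\def\sep{{\rm sep}}
\def\Zar{{\rm Zar}}
\def\ddim{{\rm ddim}}
\def\CO{{\mathcal O}}
\def\CA{{\mathcal A}}
\def\CU{{\mathcal U}}
\def\mP{{\mathbb P}}
\def\mE{{\mathbb E}}
\def\eps{\varepsilon}
\title{Height inequalities and the dimension of the set of rational points over function fields of positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a smooth projective variety of dimension $n$ over the function field of a curve in characteristic $p>0$, and let $D$ be a strict normal crossings divisor. For each real $s\in(0,n]$, we prove a height inequality of Vojta type, truncated at level one, for the sum of the $s$ smallest slopes of $\Omega_X(\log D)$. Its exceptional set has differential dimension less than $s$, and this bound cannot be improved in general. For $s=n$, we obtain Vojta's general $abc$ inequality for all rational points outside the solutions of one differential equation.

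Over a global function field, it follows that the $v$-adic closure of the rational points has Hausdorff dimension less than $n$ if $X$ is of general type, and less than $j$ if $\Lambda^j\Omega_X$ is ample.
\end{abstract}

\section{Introduction}

According to the Bombieri--Lang conjecture, a variety of general type has few rational points. Vojta's general $abc$ conjecture \cite{V98} refines this to a height inequality, which should hold outside a proper Zariski closed subset. In characteristic $0$, proofs of the conjectures of Bombieri--Lang and Vojta were recently announced by Alp\"oge with a collaborator, and by OpenAI. We know of them through reports such as the introduction of \cite{GHX}, and we make no use of them. The earlier results over function fields are surveyed in \cite{Xie}.

In characteristic $p$, these statements are false. The Frobenius morphism produces Zariski dense sets of rational points, and there are unirational varieties of general type (see \cite{Shioda} and \cite{Gasbarri}). Gillet and R\"ossler \cite[Conj. 1.1]{GR} proposed instead that a variety of general type with Zariski dense rational points is dominated by a constant variety. They proved this when the cotangent bundle is ample. Curves and subvarieties of abelian varieties had been treated by Samuel \cite{Samuel} and Hrushovski \cite{Hr}. Height inequalities are likewise known for special varieties: see Mason \cite{Mason} for the line, Wang \cite{Wang} for hyperplanes and Kim \cite{Kim} for curves. In the theorems of Mason and Wang, the exceptional set is defined by a differential equation.

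We shall prove a height inequality which is valid on every smooth projective variety, with an exceptional set which is small in the sense of differential algebra. This does not decide the conjecture of Gillet and R\"ossler. It is a different form of the Bombieri--Lang principle, and it also constrains the constant and the unirational varieties, about which their conjecture says nothing.

We need some definitions to state it.

Let $k$ be an algebraically closed field of characteristic $p>0$, let $U$ be a smooth projective connected curve over $k$ and let $K=k(U)$. Let $X$ be a smooth, projective, geometrically connected $K$-scheme of dimension $n\geq1$. Let $D\subset X$ be a divisor, possibly empty, with strict normal crossings relative to $K$. Choose a projective model $\mathcal X\to U$ on which $D$ extends to an effective Cartier divisor $\mathcal D$ and $\Omega_{X/K}(\log D)$ extends to a vector bundle $\mathcal E$.

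A point $P\in(X\setminus D)(K^\sep)$ extends to a morphism $\bar P:U_P\to\mathcal X$, where $U_P$ is the smooth projective curve with function field $K(P)$. We attach the following numbers to $P$, \emph{each of them divided by $[K(P):K]$}:
\begin{itemize}
\item the degree $d(P)$ of the different of $U_P\to U$;
\item the number $N^{(1)}(P)$ of points of $\bar P^{-1}(\mathcal D)$, without multiplicities;
\item the Harder--Narasimhan slopes $\mu_1(P)\geq\dots\geq\mu_n(P)$ of $\bar P^*\mathcal E$.
\end{itemize}
For an integer $s\in[0,n]$, let $h_s(P)$ be the sum of the $s$ smallest slopes. For real $s\in[0,n]$, define $h_s(P)$ by linear interpolation. Thus $h_n$ is a height for $K_X+D$. Let $h\geq1$ be a height for an ample line bundle.

Let $\nabla_m:X(K^\sep)\to J^m(X/K)(K^\sep)$ be the lifting to the $m$-th jet scheme. The \emph{differential dimension} of a set $\Sigma\subseteq X(K^\sep)$ is
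$$
\ddim(\Sigma):=\inf_{q=1,p,p^2,\dots}\frac{\dim\Zar(\nabla_{q-1}\Sigma)}{q}\in[0,n],
$$
with $\ddim(\emptyset):=0$. For example, the set of $p^e$-th powers in $\mP^1(K)$ has differential dimension $p^{-e}$.

\begin{theor}\label{main}
Let $0<s\leq n$ and $\eps>0$. There is a constant $C$ such that the inequality
$$
h_s(P)\leq N^{(1)}(P)+\eps\,h(P)+C\,(1+d(P))
$$
holds for all $P\in(X\setminus D)(K^\sep)$ outside a set of differential dimension $<s$.
\end{theor}

No assumption is made on the positivity of $X$, on its Kodaira--Spencer class, on $p$ or on the degree of $P$. The case $s=n$ reads as follows.

\begin{cor}\label{abc}
For each $\eps>0$, there are $m$, $C$ and a closed subset $Z\subsetneq J^m(X/K)$ such that
$$
h_{K_X+D}(P)\leq N^{(1)}(P)+\eps\,h(P)+C\,(1+d(P))
$$
for all $P\in(X\setminus D)(K^\sep)$ with $\nabla_mP\notin Z$.
\end{cor}

For rational points $d(P)=0$, and this is the inequality conjectured by Vojta. For algebraic points, we do not obtain his coefficient of $d(P)$.

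The next corollary does not mention jets. Hausdorff dimensions over a local field are normalised so that the field has dimension $1$.

\begin{cor}\label{BL}
Let $K_0$ be the function field of a geometrically connected curve over a perfect field $k_0$ of characteristic $p$, and let $v$ be a place of $K_0/k_0$. Let $X_0$ be a smooth, projective, geometrically connected $K_0$-scheme of dimension $n\geq1$. Let $S$ be the closure of $X_0(K_0)$ in $X_0(K_{0,v})$.

{\rm(a)} If $X_0$ is of general type, then $S$ has empty interior.

Suppose moreover that $k_0$ is finite.

{\rm(b)} If $X_0$ is of general type, then $\dim_H S<n$.

{\rm(c)} If $1\leq j\leq n$ and $\Lambda^j\Omega_{X_0/K_0}$ is ample, then $\dim_H S<j$.

{\rm(d)} If $X_0\subset\mP^{n+1}$ is a hypersurface of degree $\geq n+3$, then
$$\dim_H S\leq n-1+\frac{n}{\deg X_0-2}.$$
\end{cor}

{\bf Remark.} In section \ref{sec4}, we show that the bound on the exceptional set in Theorem \ref{main} cannot be lowered in general. We also exhibit hypersurfaces of general type for which $\dim_HS\geq n-1+1/(\deg X_0-1)$. For these, $\dim_HS$ is not an integer.

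Let us explain the method and what it owes to earlier work.

Like Buium--Voloch \cite{BV} and Gillet--R\"ossler, we use the whole tower of jet schemes. When $\Omega_X$ is ample, each torsor in the tower carries many functions, and the levels can be treated one at a time. In general, one has to combine many levels. Demailly \cite{Dem} discovered that jet differentials of high order behave, on average, like a power of the canonical bundle. The reason is a concentration phenomenon on a simplex, which comes from the divergence of the harmonic series. Cadorel \cite{Cad} gave an algebraic proof of the resulting existence theorem, in all characteristics. We use this idea. In particular, the bare fact that the rational points of a variety of general type satisfy \emph{some} differential equation is essentially a relative form of Cadorel's theorem.

The difficulty is to go beyond the first equation. The jets of the points under study lie in subvarieties of unknown degree, which may be singular and inseparable over $X$. All our auxiliary sections may vanish on them. We therefore replace the value of a section by its leading Taylor coefficient along a Harder--Narasimhan flag, in the spirit of Faltings and W\"ustholz \cite{FW}. We must then find a section whose leading exponent is no larger than that of a typical monomial, after weighting by the slopes. This is not a linear condition. We enforce it by two separate counts, one for the derivatives of low order and one for the others.

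The divisor $D$ is brought in at the end, by adding two coordinates and blowing up. The idea of deriving truncated inequalities from untruncated ones on auxiliary varieties is due to Vojta \cite{V00}. The shape of Theorem \ref{main} is modelled on the bound of Douady and Oesterl\'e \cite{DO} for the dimension of an attractor, with slopes in the place of Lyapunov exponents.

The text is organised as follows. Section \ref{sec2} collects what we need about slopes, jets and the simplex. Section \ref{sec3} contains the proof of Theorem \ref{main}. Section \ref{sec4} contains the proof of Corollary \ref{BL} and the examples.

{\bf Notations.} The letter $q$ denotes a power of $p$. We write $\Omega_X$ for $\Omega_{X/K}$ and $a^+$ for $\max(a,0)$. The valuations $v$ of a finite extension $L$ of $K$ are trivial on $k$ and have value group $\mathbb Z$. Heights are normalised relative to $K$; for their standard properties, see \cite[chap. 2]{BG}. Implied constants never depend on $P$.

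\section{Preliminaries}\label{sec2}

\subsection{Slopes}\label{slopes}

Let $E$ be any vector bundle on $X$. It extends to some projective model, so we may define the slopes of $E$ at $P$ and their partial sums $h_{E,s}(P)$ as in the introduction. The function $s\mapsto h_{E,s}(P)$ is convex and vanishes at $0$.

If $V\subseteq V'$ are bundles of the same rank on a curve, the $j$-th slope of $V$ is at most the $j$-th slope of $V'$. Hence the slopes of $E$ at $P$ depend on the model only up to $O(1)$. They are $O(h(P))$, because $E$ and $E^\vee$ become globally generated after an ample twist. Note also that, by Hurwitz's formula, the genus $g_P$ of $U_P$ satisfies
$$(g_P+1)/[K(P):K]=O(1+d(P)).$$

\begin{lemma}\label{flag}
Let $V$ be a vector bundle with slopes $\mu_1\geq\dots\geq\mu_n$ on a smooth projective curve of genus $g$ over $k$. There is a full flag of subbundles $V_j\subseteq V$ with $\deg(V_j/V_{j-1})=\mu_j+O_n(g+1)$.
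\end{lemma}
\begin{proof}
By refining the Harder--Narasimhan filtration, we reduce to the case where all the slopes are $\mu+O_n(g+1)$, with $\mu=\deg(V)/{\rm rk}(V)$. By Riemann--Roch, $V$ has a line subbundle $V_1$ of degree at least $\mu-g$. This degree is at most $\mu_{\max}(V)$. The slopes of $V/V_1$ are at least $\mu_{\min}(V)$ and their sum is $\deg V-\deg V_1$, so they are all $\mu+O_n(g+1)$. We conclude by induction on the rank.
\end{proof}

\subsection{Jet schemes and differential dimension}

Fix $t\in K\setminus K^p$. The Hasse derivatives $\partial_i$ of $K^\sep$ are defined by the unique $k$-algebra homomorphism $f\mapsto\sum_i\partial_i(f)\tau^i$ to $K^\sep[[\tau]]$ which lifts the identity and sends $t$ to $t+\tau$. For a $K$-algebra $B$, we have $J^m(X/K)(B)=X(B[\tau]/\tau^{m+1})$, where $K$ acts through this homomorphism. The same homomorphism defines $\nabla_m$. Changing $t$ amounts to a change of the variable $\tau$ and does not affect $\ddim$.

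Let $x_1,\dots,x_n$ be \'etale coordinates on an affine open set $X_1\subseteq X$. Then $J^m(X_1/K)=X_1\times\mathbb A^{nm}$, with coordinates $x_j^{(i)}$ $(1\leq i\leq m)$ whose values at $\nabla_mP$ are the $\partial_i(x_j(P))$. We give $x_j^{(i)}$ the \emph{weight} $i$.

Since $X_1$ is \'etale over $k(t)[x]$, each $f\in\CO(X_1)$ has a Taylor series $f(t+\tau,x+\eta)\in\CO(X_1)[[\tau,\eta_1,\dots,\eta_n]]$. The function $f^{(i)}$ on the jet scheme is the coefficient of $\tau^i$ after the substitution $\eta_j=\sum_{i\geq1}x_j^{(i)}\tau^i$. In particular
\begin{equation}\label{chain}
f^{(i)}=\sum_j\frac{\partial f}{\partial x_j}x_j^{(i)}+\big(\text{a polynomial of weight $\leq i$ in the $x_j^{(i')}$, $i'<i$}\big).
\end{equation}

\begin{lemma}\label{deriv}
Let $v$ be a place of $K(P)$ and let $e_v$ be the exponent at $v$ of the different of $t:U_P\to\mP^1$. If $v(f)\geq0$, then $v(\partial_if)\geq-2ie_v$. Moreover $\sum_ve_v/[K(P):K]=O(1+d(P))$.
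\end{lemma}
\begin{proof}
The second assertion is Hurwitz's formula. For the first, let $\pi$ be a uniformiser at $v$. Suppose that $v(t)\geq0$ and put $c=dt/d\pi$, so that $v(c)=e_v$. The equation $t(\pi+\sigma)=t(\pi)+\tau$ has the form $\tau=c\sigma+\sum_{i\geq2}c_i\sigma^i$, with $c_i\in k[[\pi]]$. Dividing by $c^2$ and inverting, we find $\sigma/c\in k[[\pi]][[\tau/c^2]]$. Hence $\sum_i\partial_i(f)\tau^i=f(\pi+\sigma)$ lies in this ring. If $v(t)<0$, apply the same argument to $1/t$, whose increment $1/(t+\tau)-1/t$ lies in $\tau k[[\pi]][[\tau]]$.
\end{proof}

Let $\CU$ be an ultrafilter on $X(K^\sep)$ and let $F$ be the corresponding ultrapower of $K^\sep$. The $\partial_i$ extend to $F$, and the identity map of $X(K^\sep)$ defines a point $P_\CU\in X(F)$. Put
$$
\delta_m(\CU):={\rm trdeg}_K\,K(\nabla_mP_\CU)=\min_{\Sigma\in\CU}\dim\Zar(\nabla_m\Sigma).
$$

\begin{lemma}\label{dim}
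{\rm(a)} The quotient $\delta_m(\CU)/(m+1)$ converges to a number $\delta(\CU)$. It is non-increasing along the powers $m+1=q$ of $p$.

{\rm(b)} We have $\ddim(\Sigma\cup\Sigma')=\max(\ddim\,\Sigma,\ddim\,\Sigma')$.

{\rm(c)} If the sets $\Sigma_1\supseteq\Sigma_2\supseteq\cdots$ all have differential dimension $\geq s>0$, then some ultrafilter $\CU$ with $\delta(\CU)\geq s$ contains all of them.

{\rm(d)} A subset of $X(K)$ of bounded height has differential dimension $0$.
\end{lemma}
\begin{proof}
(a) Let $x$ be the tuple of coordinates of $P_\CU$ in an affine embedding of a neighbourhood. Since $1,t,\dots,t^{q-1}$ is a basis of $F$ over $F^q$, we may write $x=\sum_{j<q}t^jy_j^q$. Then
\begin{equation}\label{lambda}
\partial_ix=\sum_{j<q}\binom ji t^{j-i}y_j^q\qquad(0\leq i<q),
\end{equation}
and this linear system is unitriangular. Furthermore, $\partial_i(y^q)$ equals $(\partial_{i/q}y)^q$ if $q\mid i$ and vanishes otherwise. Using $\partial_i\partial_{i'}=\binom{i+i'}{i}\partial_{i+i'}$, we get
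$$K(\partial_ix:i<aq)=K\big((\partial_iy)^q:i<a\big)\qquad(a\geq1).$$
The extension $F/K$ is separable, since $t\notin F^p$. So $K(y)/K$ has a separating transcendence basis $z$, which has $\delta_{q-1}$ elements. By Hensel's lemma, $\partial_ay$ has its entries in $K(y,\partial_1z,\dots,\partial_az)$. Setting $\delta_{-1}=0$, we obtain
$$\delta_{(a+1)q-1}-\delta_{aq-1}\leq\delta_{q-1}\qquad(a\geq0).$$
Thus $\delta_{q-1}/q$ is non-increasing. Call its limit $\delta$. Given $\eps>0$, choose $q$ with $\delta_{q-1}\leq(\delta+\eps)q$. Then $\delta_{m'}-\delta_m\leq(\delta+\eps)(m'-m+2q)$ for $m'\geq m$. Taking $m=-1$ gives $\limsup\delta_m/m\leq\delta+\eps$. Taking for $m'+1$ the least power of $p$ exceeding $m$ gives $\liminf\delta_m/m\geq\delta-p\eps$.

(b) For $\Sigma\neq\emptyset$, the number $\dim\Zar(\nabla_m\Sigma)$ is the maximum of $\delta_m(\CU)$ over all $\CU\ni\Sigma$. Indeed, the sets $\Sigma\setminus\nabla_m^{-1}(Z)$, for $Z$ closed of smaller dimension, have the finite intersection property. By (a), the infimum defining $\ddim$ is therefore a decreasing limit, and (b) follows.

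(c) Consider the set of ultrafilters which contain $\Sigma_a$ and satisfy $\delta_{q-1}(\CU)\geq sq$. It is non-empty by the proof of (b), and it is closed in the compact space of ultrafilters. It decreases as $a$ and $q$ increase. So the intersection of these sets is not empty.

(d) Such points have homogeneous coordinates in a fixed finite-dimensional $k$-subspace of $K$. Since the $\partial_i$ are $k$-linear, $\dim\Zar(\nabla_m\Sigma)$ is bounded independently of $m$.
\end{proof}

\subsection{Estimates on a simplex}

Let $H_m=1+1/2+\dots+1/m$. Let $y=(y_{ij})_{i\leq m,\,j\leq n}$ be uniformly distributed on the simplex $\{y_{ij}\geq0,\ \sum y_{ij}\leq nm\}$, and put
$$
\Theta(y):=\sum_{j=1}^n\Big|\frac1{H_m}\sum_{i=1}^m\frac{y_{ij}}i-1\Big|.
$$

\begin{lemma}\label{simplex}
{\rm(a)} As $m\to\infty$, $\Theta$ tends to $0$ in probability and each of its moments stays bounded.

{\rm(b)} For fixed $i_0$, the sum $H_m^{-1}\sum_{i\leq i_0,\,j}y_{ij}/i$ tends to $0$ in probability.

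{\rm(c)} Let $\theta,\eps>0$, $i_0\geq2\theta$ and $c_{ij}\in[0,1]$. Then
$$
{\rm Prob}\Big(\sum_{i>i_0,\,j}\frac{c_{ij}(y_{ij}-1)}{i}\geq\eps H_m\Big)\leq e^{2n\theta^2}m^{-\theta\eps}.
$$
\end{lemma}
\begin{proof}
Dirichlet's integral gives
$$
\mE\prod y_{ij}^{a_{ij}}=\frac{(nm)^{|a|}\,(nm)!}{(nm+|a|)!}\prod a_{ij}!\leq\prod a_{ij}!\,.
$$
Expanding the exponential, we deduce that for $0\leq\theta_{ij}\leq1/2$,
\begin{equation}\label{mgf}
\mE\exp\Big(\sum\theta_{ij}y_{ij}\Big)\leq\prod(1-\theta_{ij})^{-1}\leq\exp\Big(\sum\theta_{ij}+\sum\theta_{ij}^2\Big).
\end{equation}
The sum $S_j=\sum_iy_{ij}/i$ has mean $H_m\,nm/(nm+1)$ and satisfies $\mE S_j^2\leq H_m^2+2$. So $\mE(S_j-H_m)^2$ is bounded, and $\Theta\to0$ in probability. The moments are bounded by (\ref{mgf}) with $\theta_{ij}=1/(2iH_m)$. Part (b) is Markov's inequality. For (c), take $\theta_{ij}=\theta c_{ij}/i$ if $i>i_0$ and $\theta_{ij}=0$ otherwise. Then apply (\ref{mgf}), Markov's inequality and the bound $H_m\geq\log m$.
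\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec3}

{\it Outline of the proof.}

In Step I, we replace a hypothetical large exceptional set by an ultrafilter, and we lift its points to the flag bundle of $\Omega_X$. In Step II, we describe the bundle of differential polynomials over the Zariski closure $R$ of the lifted points. In Step III, we construct a section of a twist of this bundle with control on its exponents. In Step IV, we apply the product formula to its leading Taylor coefficient. A jet coordinate which is transcendental over the previous ones does not appear in the leading monomial, except at the first few levels. On average there are $\delta(\CU)$ such coordinates per level, and this is how the differential dimension enters. This proves the theorem for $D=\emptyset$. Step V deduces the general case.

{\it The proof.}

{\bf Step I.} Ultrafilters and flags.

We shall prove the following statement.

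\begin{prop}\label{ultra}
Let $\CU$ be an ultrafilter on $(X\setminus D)(K^\sep)$ with $\lim_\CU(1+d)/h=0$. Then $\lim_\CU h_s/h\leq\lim_\CU N^{(1)}/h$ for $0\leq s\leq\delta(\CU)$.
\end{prop}

This implies the theorem. Indeed, let $\Sigma_C$ be the set where the inequality of the theorem fails. Suppose that $\ddim\,\Sigma_C\geq s$ for all integers $C\geq1$. By Lemma \ref{dim}(c), some $\CU$ with $\delta(\CU)\geq s$ contains all the $\Sigma_C$. Since $h_s=O(h)$, we have $\lim_\CU(1+d)/h=0$. But $\lim_\CU(h_s-N^{(1)})/h\geq\eps$, which contradicts the proposition.

Fix $\CU$ as in the proposition and put $\delta=\delta(\CU)$. Note that $\lim_\CU h=\infty$. \emph{Until the end of Step IV, we assume that $D=\emptyset$.}

Let $Y\to X$ be the bundle of full flags of subbundles of $\Omega_X$. Let $L_1,\dots,L_n$ be the successive quotients of the universal flag, $L_1$ being the subbundle of rank one. By Lemma \ref{flag}, each $P$ lifts to a point $Q=Q(P)\in Y(K(P))$ with
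$$h_{L_j}(Q)=\mu_j(P)+O(1+d(P)).$$
Choose a line bundle $A$ on $Y$ such that $A$ and all the $A\otimes L_j^{\pm1}$ are very ample. We may take it to be a product of powers of the $L_j$ and of a line bundle coming from $X$. Then $h_A(Q)=O(h(P)+d(P))$. After multiplying $h$ by a constant, we may assume that
$$
\mu_j:=\lim_\CU\frac{\mu_j(P)}{h(P)}\in[-1,1],\qquad\lim_\CU\frac{h_A(Q)}{h(P)}\leq1.
$$

The points $Q(P)$ define a point of $Y(F)$. Let $R\subseteq Y$ be the Zariski closure of its image, and let $\rho=\dim R$. Thus $R$ is integral, its function field $K(R)$ is a subfield of $F$, and $Q(P)\in R$ for $\CU$-almost all $P$.

We shall use two facts on cohomology. First, by Fujita's vanishing theorem \cite{Fujita}, there is an $a_0$ such that $H^1(R,A^a\otimes N)=0$ for all $a\geq a_0$ and all nef line bundles $N$. Secondly,
\begin{equation}\label{growth}
\dim H^i\big(R,A^{a}\otimes L_1^{a_1}\otimes\dots\otimes L_n^{a_n}\big)=O\Big(\big(1+|a|+\sum|a_j|\big)^\rho\Big).
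\end{equation}
This standard bound follows by induction on the dimension, by restricting to general divisors of $A$ and of the $A\otimes L_j$.

{\bf Step II.} Differential polynomials on $R$.

A \emph{chart} is a non-empty affine open set $R_\alpha\subseteq R$, together with
\begin{itemize}
\item \'etale coordinates $x_1,\dots,x_n$ on an affine open set $X_\alpha\subseteq X$ containing the image of $R_\alpha$;
\item a basis $\omega_j=\sum_ag_{ja}\,dx_a$ of the pull-back of $\Omega_X$ to $R_\alpha$, adapted to the flag;
\item a trivialisation of $A$ over $R_\alpha$.
\end{itemize}
In a chart, we use the jet coordinates $\xi_{ij}:=\sum_ag_{ja}x_a^{(i)}$. We list them in the order $\xi_{11},\dots,\xi_{1n},\xi_{21},\dots$ By (\ref{chain}), the coordinates of two charts are related by
\begin{equation}\label{trans}
\xi'_{ij}=u_j\,\xi_{ij}+\big(\text{a polynomial of weight $\leq i$ in the earlier variables}\big),
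\end{equation}
where the unit $u_j$ is defined by $\omega_j'=u_j\omega_j$ in $L_j$.

For $m,w\geq1$, the polynomials of weight $\leq w$ in the $\xi_{ij}$, $i\leq m$, therefore form a vector bundle $\CA_{m,w}$ on $R$. Order the monomials $\xi^l$ lexicographically, comparing the last variable first. By (\ref{trans}), this defines a filtration of $\CA_{m,w}$ whose graded pieces are the line bundles
$$L^l:=\bigotimes_jL_j^{\sum_il_{ij}},\qquad\sum_{i,j}i\,l_{ij}\leq w.$$

We now fix one chart $R_1$. Unless otherwise stated, $\xi$ denotes its coordinates. Let $\tilde R$ be the normalisation of $R$.

\begin{lemma}\label{poles}
There is an effective Weil divisor $E$ on $\tilde R$, independent of $m$ and $w$, with the following property. When a local section of $\CA_{m,w}$ is written as a polynomial in $\xi$, its coefficients have poles bounded by $wE$.
\end{lemma}
\begin{proof}
Only the finitely many prime divisors of $\tilde R$ lying over $R\setminus R_1$ matter. Let $\nu$ be the valuation of one of them, and let $x'$ be the \'etale coordinates of a chart $R_\alpha$ containing its centre. The Taylor series of $x'_j$ with respect to $(t,x)$ defines an element of $K(R)[[\tau,\eta]]$. Since $X_1\cap X_\alpha$ is \'etale over $k(t)[x]$, this element is a component of the solution of a polynomial system with invertible Jacobian. By the implicit function theorem, it converges $\nu$-adically near the origin. So its coefficients of total degree $i\geq1$ have valuation $\geq-ci$, for some constant $c$.

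Taking account of the matrix $(g_{ja})^{-1}$, we see that the coefficients of $x_j'^{(i)}$, as a polynomial in $\xi$, have valuation $\geq-c'i$, with $c'$ independent of $i$. The monomials of weight $\leq w$ in the $x_j'^{(i)}$ generate $\CA_{m,w}$ over $R_\alpha$, and the lemma follows.
\end{proof}

Let $z_{ij}\in F$ be the value of $\xi_{ij}$ at the jet of $P_\CU$. Call $(i,j)$ \emph{free} if $z_{ij}$ is transcendental over the field generated by $K(R)$ and the earlier $z_{i'j'}$. Let $r_i$ be the number of $j$ such that $(i,j)$ is free. Then $r_1+\dots+r_m$ lies between $\delta_m(\CU)-\rho$ and $\delta_m(\CU)$. By Lemma \ref{dim}(a) and partial summation,
\begin{equation}\label{logmean}
\lim_{m\to\infty}\frac1{H_m}\sum_{i\leq m}\frac{r_i}i=\delta.
\end{equation}
We put $c_{ij}=0$ if $(i,j)$ is free and $c_{ij}=\mu_j^+$ otherwise.

{\bf Step III.} The auxiliary section.

Let $\eps$ be the inverse of a positive integer. Put $\theta=(\rho+1)/\eps$ and $i_0=2\theta$. For $m>i_0$ and a sufficiently divisible integer $T$, put
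$$
w=nmT,\qquad\lambda=H_mT,\qquad M=A^{\eps\lambda}\otimes(L_1\otimes\dots\otimes L_n)^{-\lambda}.
$$
For an exponent $l$, write $|l|_0=\sum_{i\leq i_0,\,j}l_{ij}$. Call $l$ \emph{bad} if
$$\sum_{i>i_0,\,j}c_{ij}\,(l_{ij}-T/i)\geq\eps\lambda.$$

\begin{lemma}\label{siegel}
For all large $m$, there are $T$ and a section $\Phi\in H^0(R,\CA_{m,w}\otimes M)$ such that

{\rm(i)} no monomial $\xi^l$ with $l$ bad occurs in $\Phi$;

{\rm(ii)} some monomial $(\xi-z)^l$ with $|l|_0<\eps\lambda$ occurs in the Taylor expansion of $\Phi$ at $z$.
\end{lemma}
\begin{proof}
Let $B$ be the number of exponents of weight $\leq w$, that is, the rank of $\CA_{m,w}$. As $T\to\infty$, the points $y_{ij}=i\,l_{ij}/T$ become equidistributed in the simplex of Lemma \ref{simplex}. We write $\Theta(l)$ for $\Theta(y)$. In this proof, the implied constants are independent of $m$ and $T$. The symbol $o(1)$ denotes a quantity whose upper limit in absolute value, as $T\to\infty$, tends to $0$ as $m\to\infty$.

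The graded pieces of $\CA_{m,w}\otimes M$ are the line bundles
$$M_l=A^{\eps\lambda}\otimes\bigotimes_jL_j^{\sum_il_{ij}-\lambda}.$$
The absolute values of the exponents of the $L_j$ add up to $\lambda\Theta(l)$. By (\ref{growth}), we have $\dim H^i(M_l)=O(\lambda^\rho(1+\Theta(l))^\rho)$. By Cauchy--Schwarz and Lemma \ref{simplex}(a), any set $I$ of $o(1)B$ exponents thus satisfies
\begin{equation}\label{few}
\sum_{l\in I}\dim H^i(R,M_l)=o(1)B\lambda^\rho.
\end{equation}

\emph{The number of sections.} Let $\Gamma=H^0(R,\CA_{m,w}\otimes M)$. The long exact sequences of the filtration give
$$\dim\Gamma\geq\sum_l\big(\dim H^0(M_l)-\dim H^1(M_l)\big).$$
If $\Theta(l)<\eps/2$, then $M_l$ is the product of $A^{\eps\lambda/2}$ and a globally generated line bundle. For large $T$, we then have $H^1(M_l)=0$ and $\dim H^0(M_l)\geq(\eps\lambda/2)^\rho/\rho!$. The other exponents number $o(1)B$, by Lemma \ref{simplex}(a). Hence, by (\ref{few}),
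\begin{equation}\label{many}
\dim\Gamma\geq\Big(\frac{(\eps/2)^\rho}{\rho!}-o(1)\Big)B\lambda^\rho.
\end{equation}

\emph{Condition} (i). The sections satisfying (i) form a subspace $\Gamma_1$. By Lemma \ref{poles}, the coefficient of a given monomial lies in $H^0(\tilde R,M(wE))$. Since $\lambda\leq w$, this space has dimension $O(w^\rho)=O(m^\rho\lambda^\rho)$. By Lemma \ref{simplex}(c), the number of bad exponents is $O(m^{-\rho-1}B)$ for large $T$. So $\Gamma_1$ has codimension $o(1)B\lambda^\rho$ in $\Gamma$.

\emph{Condition} (ii). In the generic fibre of $\CA_{m,w}\otimes M$, the polynomials violating (ii) form a $K(R)$-subspace $G$. The monomials $(\xi-z)^l$ of weight $\leq w$ are a basis of the polynomials of weight $\leq w$ over $F$. So $\dim G$ is at most the number of $l$ with $|l|_0\geq\eps\lambda$, which is $o(1)B$ by Lemma \ref{simplex}(b). The filtration induced on $G$ has exactly $\dim G$ non-zero graded pieces. Hence the $K$-vector space $\Gamma_2=\Gamma\cap G$ has at most $\dim G$ non-zero graded pieces, and each of them embeds in the corresponding $H^0(M_l)$. By (\ref{few}), $\dim\Gamma_2=o(1)B\lambda^\rho$.

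In view of (\ref{many}), we have $\dim\Gamma_1>\dim\Gamma_2$ if $m$ and then $T$ are large. Any $\Phi\in\Gamma_1\setminus\Gamma_2$ has the required properties.
\end{proof}

{\bf Step IV.} The leading coefficient.

Fix $m$, $T$ and $\Phi$ as in Lemma \ref{siegel}. We introduce a second order on the exponents. Write $l\prec l'$ if $|l|_0<|l'|_0$, or if $|l|_0=|l'|_0$ and $l_{ij}<l'_{ij}$ at the \emph{first} index where they differ. This order is compatible with addition. From now on, $l$ is the least exponent occurring in the Taylor expansion of $\Phi$ at $z$.

\begin{lemma}\label{upper}
We have $\sum_{i,j}\mu_jl_{ij}\leq T\sum_{i,j}c_{ij}/i+2\eps\lambda$.
\end{lemma}
\begin{proof}
By (ii), $|l|_0<\eps\lambda$. So the terms with $i\leq i_0$ contribute at most $\eps\lambda$.

Let $(i,j)$ be free, with $i>i_0$. We claim that $l_{ij}=0$. Expand $\Phi$ at $z$ in the variables preceding $\xi_{ij}$ only, and let $\Psi$ be the coefficient whose exponent agrees with $l$ in those variables. Then $\Psi$ is a non-zero polynomial in $\xi_{ij}$ and the later variables. Its coefficients lie in the field generated by $K(R)$ and the earlier $z_{i'j'}$. By the minimality of $l$, it is divisible by $(\xi_{ij}-z_{ij})^{l_{ij}}$. Since $z_{ij}$ is transcendental over that field, the claim follows.

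Finally, some exponent $l'$ with $l'\geq l$ componentwise occurs in $\Phi$ as a polynomial in $\xi$. By (i), it is not bad. Hence
$$
\sum_{i>i_0,\,j}\mu_jl_{ij}\leq\sum_{i>i_0,\,j}c_{ij}l_{ij}\leq\sum_{i>i_0,\,j}c_{ij}l'_{ij}\leq T\sum_{i,j}\frac{c_{ij}}i+\eps\lambda.\qedhere
$$
\end{proof}

\begin{lemma}\label{lower}
For $\CU$-almost all $P$, we have $h_{M\otimes L^l}(Q)\geq-O(1+d(P))$, with a constant depending on $\Phi$.
\end{lemma}
\begin{proof}
For $\CU$-almost all $P$, the point $Q$ lies in $R_1$, and $l$ is the least exponent in the Taylor expansion of $\Phi(Q)$ at $\nabla_mP$. Fix such a $P$.

Let $\zeta$ and $\zeta'$ be the jet coordinates of two charts containing $Q$, centred at $\nabla_mP$. By (\ref{trans}), $\zeta'_{ij}-u_j(Q)\zeta_{ij}$ is a polynomial without constant term in the earlier variables. Each of its monomials is $\succ\zeta_{ij}$. So the least exponent is $l$ in every chart, and the leading coefficients $\phi_\alpha$ in the various charts define a non-zero element of the fibre of $M\otimes L^l$ at $Q$.

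Cover $R$ by finitely many charts of the form $R_\alpha=\{a_\alpha\neq0\}$, where the $a_\alpha$ are sections of one power of $A$. For each place $v$ of $K(P)$, choose $\alpha=\alpha(v)$ such that $v((a_\beta/a_\alpha)(Q))\geq0$ for all $\beta$. The usual local decomposition of the height reads
\begin{equation}\label{prod}
h_{M\otimes L^l}(Q)=\frac1{[K(P):K]}\sum_vv(\phi_{\alpha(v)})+O(1).
\end{equation}
Each $f\in\CO(R_\alpha)$ is integral over the $K$-algebra generated by the $a_\beta/a_\alpha$. So there is an effective divisor $Z$ on $U$, independent of $P$, such that $v(f(Q))\geq-v(Z)$ whenever $\alpha(v)=\alpha$. Here $v(Z)$ is the multiplicity at $v$ of the pull-back of $Z$ to $U_P$.

Apply Lemma \ref{deriv} to $f(Q)$. Over the support of $Z$, first multiply by a fixed element of $K^\times$ to clear the pole, and use Leibniz's rule. After enlarging $Z$, we get $v(\partial_i(f(Q)))\geq-2me_v-v(Z)$ for $i\leq m$.

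Now $\phi_\alpha$ is a fixed polynomial in finitely many elements of the form $\partial_i(f(Q))$. So $v(\phi_{\alpha(v)})\geq-ce_v-v(Z')$, with $c$ and $Z'$ independent of $P$. We conclude by (\ref{prod}) and the second part of Lemma \ref{deriv}.
\end{proof}

Divide the inequality of Lemma \ref{lower} by $h(P)$ and pass to the limit along $\CU$. This gives $0\leq\eps\lambda-\lambda\sum_j\mu_j+\sum_{i,j}\mu_jl_{ij}$. By Lemma \ref{upper}, we obtain, for all large $m$,
$$
\sum_j\mu_j\leq\frac1{H_m}\sum_{i\leq m}\frac1i\sum_jc_{ij}+3\eps.
$$
Let $g$ be the piecewise linear function on $[0,n]$ with $g(j)=\mu_1^++\dots+\mu_j^+$ for integers $j$. It is concave, and $\sum_jc_{ij}\leq g(n-r_i)$. Apply Jensen's inequality and (\ref{logmean}), letting $m\to\infty$ and then $\eps\to0$. We find
$$\sum_j\mu_j\leq g(n-\delta).$$
Put $\psi(s)=\lim_\CU h_s/h$. If $n_+$ is the number of positive $\mu_j$ and $s'=\max(\delta,n-n_+)$, then $g(n-\delta)=\sum_j\mu_j-\psi(s')$. Hence $\psi(s')\leq0$. As $\psi$ is convex and $\psi(0)=0$, we get $\psi(s)\leq0$ for all $s\leq\delta$. This proves Proposition \ref{ultra} when $D=\emptyset$.

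{\bf Step V.} The divisor $D$.

Now let $D$ be arbitrary. We keep the notation $\psi(s)=\lim_\CU h_s/h$, where $h_s$ refers to $\Omega_X(\log D)$. Fix an integer $\kappa\geq1$.

{\bf Substep V.1.} An auxiliary variety.

On $X\times\mP^1\times\mP^1$, let $0_i$ and $\infty_i$ be the divisors of zeros and poles of the coordinate of the $i$-th line. The divisor $D+0_1+\infty_1+0_2+\infty_2$ has strict normal crossings. We call it the boundary. Put
$$E_1=D-\kappa\,0_1,\qquad E_2=\infty_1-\kappa\,0_2.$$
We claim that, after repeatedly blowing up intersections of two boundary components, the positive part $E_i^+$ of the pull-back of $E_i$ becomes disjoint from its negative part. Here the boundary is replaced by its reduced preimage at each stage.

To see this, consider the pairs of components which meet and whose coefficients $a,b$ in $E_1$ have opposite signs. Blow up the intersection of a pair for which $(\max(|a|,|b|),\min(|a|,|b|))$ is lexicographically largest. This separates the pair. The exceptional divisor has coefficient $a+b$, and every new pair has a smaller invariant. So the process stops. We then treat $E_2$ in the same way, which preserves the property for $E_1$.

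Call $X'$ the resulting smooth projective variety and $D'$ its boundary. We omit pull-backs from the notation. These blow-ups do not change the logarithmic cotangent bundle, so
\begin{equation}\label{logcot}
\Omega_{X'}(\log D')=\Omega_X(\log D)\oplus\CO^2.
\end{equation}
Checking on each component of $D'$, we also see that
\begin{equation}\label{bdry}
D'\leq0_1+0_2+\infty_2+E_1^++E_2^+.
\end{equation}

{\bf Substep V.2.} Lifting the points.

Let $P\in(X\setminus D)(K^\sep)$. Write $\bar P^*\mathcal D=\sum_vm_v[v]$ and put $Z=\sum_v\lceil m_v/\kappa\rceil[v]$. Choose distinct points $v_1,v_2\in U_P$ outside $Z$, and put $b=\lceil(\deg Z+g_P)/\kappa\rceil$. By Riemann--Roch, there are $f_1,f_2\in K(P)^\times$ with
$$
{\rm div}f_1\geq Z-(\deg Z+g_P)[v_1],\qquad{\rm div}f_2\geq b[v_1]-(b+g_P)[v_2].
$$
Their heights as points of $\mP^1$ satisfy
$$
h(f_1)\leq N^{(1)}(P)+\frac{h_D(P)}\kappa+O(1+d(P)),\qquad h(f_2)\leq\frac{h_D(P)}\kappa+O(1+d(P)).
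$$
Since $E_i^+$ is disjoint from the negative part of $E_i$, the positive part of a Weil function for $E_i$ is a Weil function for $E_i^+$. At the point $(P,f_1,f_2)$ and the place $v$, these positive parts are
$$\big(m_v-\kappa\,v(f_1)^+\big)^+\quad\text{and}\quad\big(v(1/f_1)^+-\kappa\,v(f_2)^+\big)^+,$$
and both vanish by construction.

For $\gamma=(\gamma_1,\gamma_2)\in(K^\times)^2$, let $P'=(P,\gamma_1f_1,\gamma_2f_2)$. This is a point of $X'\setminus D'$ with $d(P')=d(P)$. Multiplication by $\gamma$ changes the heights above by $O_\gamma(1)$. So (\ref{bdry}) gives
\begin{equation}\label{hD}
h_{D'}(P')\leq N^{(1)}(P)+\frac{3h_D(P)}\kappa+O_\gamma(1+d(P)).
\end{equation}
Let $h'\geq1$ be an ample height on $X'$. Then $h(P)=O(h'(P'))$. We also have $h'(P')\leq O(h(P))+O_\gamma(1+d(P))$, because $X'$ has an ample divisor which is a pull-back from $X\times\mP^1\times\mP^1$ minus an effective divisor supported on $D'$.

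{\bf Substep V.3.} Conclusion.

By (\ref{lambda}), the $m$-jets of the elements of $(K^\times)^2$ are Zariski dense in $\mathbb A^{2(m+1)}$ for every $m$. By Lemma \ref{dim}, there is an ultrafilter $\mathcal V$ on $(K^\times)^2$ all of whose members have the same property. Consider the ultrafilter on the pairs $(\gamma,P)$ given by the iterated limit $\lim_{\gamma,\mathcal V}\lim_{P,\CU}$. Let $\CU'$ be its image under $(\gamma,P)\mapsto P'$. The terms $O_\gamma(1+d(P))/h(P)$ vanish in this limit.

In the corresponding ultrapower, the Hasse derivatives of $\gamma_1,\gamma_2$ of all orders $\geq0$ are algebraically independent over the field generated by $K$ and the jets of $(P,f_1,f_2)$. Indeed, a relation would give a non-zero polynomial over $F$ vanishing on a Zariski dense set of $K$-points. By Leibniz's rule, the same independence holds for $\gamma_1f_1,\gamma_2f_2$. Hence $\delta(\CU')=\delta+2$.

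The case already proved, applied to $X'$ with the empty divisor, now gives
$$\lim\,h_{\Omega_{X'},\,\delta+2}(P')/h(P)\leq0.$$
In passing from $\Omega_{X'}$ to $\Omega_{X'}(\log D')$, no slope at $P'$ decreases and the sum of the slopes increases by $h_{D'}(P')$, both up to $O(1)$. By (\ref{logcot}), the limiting slopes of the latter bundle are those of $\Omega_X(\log D)$ together with two zeros. The sum of the $\delta+2$ smallest of them is therefore $\psi(s')$, for some $s'\in[\delta,n]$. With (\ref{hD}), we get
$$
\psi(s')\leq\lim_\CU\frac{N^{(1)}}h+\frac3\kappa\lim_\CU\frac{h_D}h.
$$
The right-hand side is non-negative. By convexity, it also bounds $\psi(s)$ for $0\leq s\leq\delta$. Letting $\kappa\to\infty$, we obtain Proposition \ref{ultra}, and hence Theorem \ref{main}. \qed

\section{Proof of Corollary \ref{BL} and examples}\label{sec4}

We take $k=\bar k_0$, $K=kK_0$, $X=X_{0,K}$ and $D=\emptyset$.

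\begin{lemma}\label{haus}
Let $\Sigma\subseteq X_0(K_0)$ and let $S$ be its closure in $X_0(K_{0,v})$. If $\ddim\,\Sigma<n$, then $S$ has empty interior. If $k_0$ is finite, then $\dim_HS\leq\ddim\,\Sigma$.
\end{lemma}
\begin{proof}
Take for $t\in K_0$ a uniformiser at $v$. Fix $q$ and put $a=\dim\Zar(\nabla_{q-1}\Sigma)$. The formula $x=\sum_{j<q}t^jy_j^q$ defines a homeomorphism $y\mapsto x$ from $K_{0,v}^{Nq}$ to $K_{0,v}^N$, and $|x-x'|\leq|y-y'|^q$. Let $x$ be a tuple of $N$ regular functions on an open subset of $X_0$. By (\ref{lambda}), $(\partial_ix)_{i<q}$ is the image of $y$ under a finite morphism. So the tuples $y$ attached to the points of $\Sigma$ lie in an algebraic set $W$ of dimension $\leq a$. By continuity, the same holds for the points of $S$.

If $S$ has an interior point, take for $x$ \'etale coordinates there. Then $W$ contains a ball of $K_{0,v}^{nq}$, so $a=nq$ for every $q$. This proves the first assertion.

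For the second, take for $x$ the coordinates of an affine embedding. We may replace $W$ by the Zariski closure of $W(K_{0,v})$. This is geometrically reduced, and the points of its smooth locus form an analytic manifold. By induction on the dimension, $\dim_HW(K_{0,v})\leq a$. The inequality $|x-x'|\leq|y-y'|^q$ then gives $\dim_HS\leq a/q$.
\end{proof}

{\bf Proof of Corollary \ref{BL}.} Suppose that $h_s\geq ch-O(1)$ on a set $\Sigma\subseteq X(K)$, with $c>0$. Apply Theorem \ref{main} with $\eps=c/2$. The points of $\Sigma$ outside the exceptional set have bounded height, so $\ddim\,\Sigma<s$ by Lemma \ref{dim}(b),(d). By Lemma \ref{haus}, it remains to find such lower bounds.

If $X$ is of general type, then $h_n\geq ch-O(1)$ outside a proper closed subset. The points of that subset have differential dimension $\leq n-1$. This proves (a) and (b).

By Lemma \ref{flag}, for $P\in X(K)$ the number $h_j(P)$ is, up to $O(1)$, the degree of a quotient line bundle of $\bar P^*\Lambda^j\mathcal E$. If $\Lambda^j\Omega_X$ is ample, one of its symmetric powers stays globally generated after twisting by the inverse of an ample line bundle. So $h_j\geq ch-O(1)$, which proves (c).

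For a hypersurface, let $h$ be the height for $\CO(1)$. The bundle $\Lambda^{n-1}\Omega_X(n)$ is globally generated, as a quotient of the restriction of $\Lambda^{n-1}\Omega_{\mP^{n+1}}(n)$. So $h_{n-1}\geq-nh-O(1)$, while $h_n=(\deg X-n-2)h+O(1)$. For $0\leq\theta\leq1$, we get
$$h_{n-1+\theta}\geq\big(\theta(\deg X-2)-n\big)h-O(1),$$
which proves (d). \qed

If $K_X+D$ is big, the same proof gives (a) and (b) for the integral points of $X\setminus D$, since $N^{(1)}$ is bounded on them.

{\bf Example 1.} Let $X=(\mP^1)^n$ and let $D$ be the union of the preimages of $\{0,1,\infty\}$. Let $q_1,\dots,q_n$ be powers of $p$, not all equal to $1$, and put $s_0=\sum_j1/q_j$. Consider the points
$$P=(\gamma_1^{q_1}t^a,\dots,\gamma_n^{q_n}t^a),$$
where $\gamma_j\in K^\times$ and $a$ is a power of $p$, large with respect to $\gamma$. All the slopes are $a\deg t+O_\gamma(1)$, whereas $N^{(1)}(P)\leq s_0\,a\deg t+O_\gamma(1)$. So for every $s>s_0$, for small $\eps$ and for any $C$, these points are exceptional in Theorem \ref{main}.

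For fixed $\gamma$ and $q$, the jets $\nabla_{q-1}P$ with $a\geq q$ are infinitely many scalar multiples of $\nabla_{q-1}(\gamma_1^{q_1},\dots,\gamma_n^{q_n})$. Their Zariski closure contains this vector. So the exceptional set has differential dimension at least $s_0$, and $s$ may be taken arbitrarily close to $s_0$.

{\bf Example 2.} Let $k_0$ be finite, $n\geq2$ and $q\geq n+2$. Let $X_0\subset\mP^{n+1}$ be the smooth hypersurface of degree $q+1$ with affine equation
$$
z-z^q-x^qy+xy^q=x_3^{q+1}+\dots+x_n^{q+1}.
$$
It is of general type, and it is unirational in the manner of \cite{Shioda}: the substitution $x=u^q$, $z=w+uy$ turns the left-hand side into $w-w^q+(u-u^{q^2})y$, and one can solve for $y$.

Hence $S$ contains the points given by all parameters $u,w,x_3,\dots,x_n\in K_{0,v}$ with $u\neq u^{q^2}$. Since $\partial y/\partial w\neq0$, the projection of $S$ to the coordinates $(x,y,x_3,\dots,x_n)$ contains the product of the set of $q$-th powers of a ball with a ball of dimension $n-1$. Together with Corollary \ref{BL}(d), this gives
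$$
n-1+\frac1q\;\leq\;\dim_HS\;\leq\;n-1+\frac n{q-1}\;<\;n.
$$

\end{document}
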